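\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stability and the Ma--Trudinger--Wang condition]{Quantitative stability of optimal transport maps and the Ma--Trudinger--Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

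\begin{abstract}
We show that the weak Ma--Trudinger--Wang (MTW) condition, which governs the regularity of optimal transport maps, also governs their stability. Under this condition, on $c$-convex domains and for an almost log-concave source, the optimal map is a $\frac13$-H\"older function of the target measure, from $W_2$ to $L^2$, uniformly over all targets. This rate was known for the quadratic cost, where it is sharp. Conversely, if the condition fails at one point, then no source whose density is bounded above and below near that point admits an exponent larger than $\frac{n+1}{3n+4}$. Thus local one-third stability is equivalent to MTW. We also show that the volume measure of a closed locally symmetric space is one-third stable if and only if the sectional curvature is nonnegative. The proofs rest on a stability estimate for Laguerre cells that is independent of their number, and on the construction of a cell with many components.
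\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability in optimal transport}
Let $n\geq2$, and let $X$ and $Y$ be compact subsets of $\R^n$ or of a complete, connected, $n$-dimensional Riemannian manifold, with distance $d$. Fix a cost $c:X\times Y\to\R$ and a probability measure $\mu=\rho\,dx$ on $X$. For the costs considered below, each probability measure $\nu$ on $Y$ determines a $\mu$-a.e.\ unique minimizer $T_\nu$ in
\begin{align*}
\mathcal C(\mu,\nu):=\min_{T_\#\mu=\nu}\int_X c(x,T(x))\,d\mu,
\end{align*}
and $T_\nu$ induces the only optimal plan \cite[Chapter 10]{Vil}, \cite{McC01}.

\begin{defin}
The measure $\mu$ is \emph{$\alpha$-stable over $Y$} if there is $C>0$ such that, for all probability measures $\nu_0$, $\nu_1$ on $Y$,
\begin{align*}
\Big(\int_X d(T_{\nu_0},T_{\nu_1})^2\,d\mu\Big)^{1/2}\leq C\,W_2(\nu_0,\nu_1)^\alpha .
\end{align*}
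Here $W_2$ is the quadratic Wasserstein distance associated to $d$.
\end{defin}

The targets are arbitrary, so the maps are in general discontinuous. This is the situation in computations, where the target is replaced by a measure with many atoms. For the squared distance on any Riemannian manifold, bounded densities are $\frac14$-stable with no curvature assumption \cite{Mer,HZ}. For the quadratic cost in $\R^n$, the uniform measure on a convex body is $\frac13$-stable, and this cannot be improved \cite{OAI,LM}. In this paper we determine which smooth costs have the better rate.

\subsection{Statement of results}
When $X$, $Y\subset\R^n$, write $p_y(x):=-\nabla_yc(x,y)$ and $q_x(y):=-\nabla_xc(x,y)$. We use the following conditions, imposed for all $x\in X$ and $y\in Y$:
\begin{align}
&c\text{ is }C^4\text{ near }X\times Y\text{ and }\det D^2_{xy}c\neq0,\label{Reg}\tag{Reg}\\
&p_y\text{ is injective on }X\text{ and }q_x\text{ is injective on }Y,\label{Twist}\tag{Twist}\\
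&X_y:=p_y(X)\text{ and }q_x(Y)\text{ are convex with nonempty interior}.\label{Conv}\tag{Conv}
\end{align}

\begin{defin}
Given $(x,y)$ and vectors $\xi$, $\zeta$, define $y_s$ for small $s$ by $q_x(y_s)=q_x(y)+s\zeta$, and put
\begin{align*}
\fS_{(x,y)}(\xi,\zeta):=-\frac{d^2}{ds^2}\Big|_{s=0}D^2_xc(x,y_s)(\xi,\xi).
\end{align*}
The \emph{weak Ma--Trudinger--Wang condition} \cite{MTW,TW} holds at $(x,y)$ if
\begin{align}
\fS_{(x,y)}(\xi,\zeta)\geq0\quad\text{whenever }\xi\cdot\zeta=0.\label{MTW}\tag{MTW}
\end{align}
\end{defin}
The same definition applies to $c=d^2/2$ on a manifold, away from the cut locus.

The one-third theorems for the quadratic cost assume a log-concave source. We assume slightly less than log-concavity, in each of the charts $p_y$.

\begin{defin}\label{def: LC}
The measure $\mu$ is \emph{almost log-concave} if $\rho$ lies between two positive constants on $X$, and there is $\Delta\geq\sup_y\diam X_y$ such that each $(p_y)_\#\mu$ has a density $e^{-V_y}$ with $V_y(p)+|p|^2/(2\Delta^2)$ convex in the interior of $X_y$.
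\end{defin}

Under \eqref{Reg}, this holds for the normalized restriction of any positive $C^2$ density to a sufficiently small ball. Indeed, $D^2V_y$ stays bounded while $\diam X_y\to0$. Our first result is the following.

\begin{thm}\label{thm: stable}
Suppose \eqref{Reg}, \eqref{Twist}, \eqref{Conv} and \eqref{MTW} hold on $X\times Y$, and $\mu$ is almost log-concave. Then $\mu$ is $\frac13$-stable over $Y$.
\end{thm}

Our second result is a converse. It shows that no smoothness or convexity of the source can make up for a failure of \eqref{MTW}.

\begin{thm}\label{thm: unstable}
Suppose either that \eqref{Reg} and \eqref{Twist} hold, or that $c=d^2/2$ on a complete Riemannian manifold. Let $\bar x$ and $\bar y$ be interior points of $X$ and $Y$, with $\bar x$ outside the cut locus of $\bar y$ in the Riemannian case. Assume that \eqref{MTW} fails at $(\bar x,\bar y)$, and that $\rho$ lies between two positive constants near $\bar x$. If $\mu$ is $\alpha$-stable over $Y$, then
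\begin{align*}
\alpha\leq\frac{n+1}{3n+4}<\frac13 .
\end{align*}
\end{thm}

The two theorems give a characterization of \eqref{MTW}.

\begin{cor}\label{cor: equivalence}
Let $U$, $V\subset\R^n$ be open, and let $c\in C^4(U\times V)$ satisfy $\det D^2_{xy}c\neq0$. The following are equivalent.
\begin{enumerate}
\item \eqref{MTW} holds on $U\times V$.
\item For each $(\bar x,\bar y)\in U\times V$ and all sufficiently small $r>0$, the uniform measure on $\overline B_r(\bar x)$ is $\frac13$-stable over $\overline B_r(\bar y)$.
\item For each $(\bar x,\bar y)\in U\times V$ and all sufficiently small $r>0$, this measure is $\alpha$-stable over $\overline B_r(\bar y)$ for some $\alpha>\frac{n+1}{3n+4}$.
\end{enumerate}
\end{cor}

For $c=d^2/2$ and orthonormal $\xi$, $\zeta$, the number $\fS_{(x,x)}(\xi,\zeta)$ is $\frac23$ times the sectional curvature of their span \cite{Loe}. So the one-third theorem is false wherever there is negative curvature. For example, the uniform measure on a disc in the hyperbolic plane has exponent at most $\frac3{10}$ over that disc. On locally symmetric spaces we can handle the cut locus, and we obtain a global equivalence.

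\begin{thm}\label{thm: symmetric}
Let $M$ be a closed, connected, locally symmetric space of dimension $n\geq 2$, and let $c=d^2/2$. The normalized volume measure is $\frac13$-stable over $M$ if and only if $M$ has nonnegative sectional curvature.
\end{thm}

The stable examples include flat tori, spheres, Grassmannians, compact Lie groups with bi-invariant metrics, and their products.

The positive results come from an estimate in semi-discrete transport.

\begin{defin}
Let $y_1,\dots,y_N\in Y$ be distinct. For $\psi\in\R^N$ put
\begin{align*}
\varphi_\psi(x):=\max_i(-c(x,y_i)-\psi^i),\qquad \Lag_i(\psi):=\{x\in X\mid -c(x,y_i)-\psi^i=\varphi_\psi(x)\},
\end{align*}
and $G^i(\psi):=\mu(\Lag_i(\psi))$. The map equal to $y_i$ on the \emph{Laguerre cell} $\Lag_i(\psi)$ is denoted by $T_\psi$. If $G^i(\psi)>0$, let $\mu_{i,\psi}$ be the image under $p_{y_i}$ of the normalized restriction of $\mu$ to this cell. Finally, let
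\begin{align*}
I(\psi_0,\psi_1):=\langle G(\psi_0)-G(\psi_1),\psi_1-\psi_0\rangle\geq 0.
\end{align*}
\end{defin}

\begin{thm}\label{thm: cells}
Assume the hypotheses of Theorem \ref{thm: stable}, or those of Theorem \ref{thm: symmetric} with nonnegative curvature. There is $C$, independent of $N$ and of the points $y_i$, such that for all $\psi_0$, $\psi_1\in\R^N$,
\begin{align*}
\sum_{i=1}^N\min(G^i(\psi_0),G^i(\psi_1))\,W_2(\mu_{i,\psi_0},\mu_{i,\psi_1})^2\leq C\Big(\|G(\psi_0)-G(\psi_1)\|_1+\sqrt{I(\psi_0,\psi_1)}\Big).
\end{align*}
Terms in which the minimum vanishes are read as zero.
\end{thm}

\begin{rmk}
The quadratic cost shows that $\frac13$ cannot be increased in Theorem \ref{thm: stable}, but we do not claim that it is optimal for each individual cost. We also do not find the exact exponent when \eqref{MTW} fails. For the volume measure of a closed manifold on which it fails, Theorem \ref{thm: unstable} and \cite{HZ} place that exponent in $[\frac14,\frac{n+1}{3n+4}]$.
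\end{rmk}

\subsection{Outline of the paper}
Section \ref{sec: convexity} extracts from the curvature assumptions an approximate convexity property of Laguerre cells. Its error is proportional to the distance between neighboring target points. Section \ref{sec: flux} bounds the flux of mass between cells, weighted by this distance. In Section \ref{sec: cells} these are combined in a Brunn--Minkowski argument that proves Theorem \ref{thm: cells}. Section \ref{sec: maps} passes from cells to maps, by comparing perturbations of the target with perturbations of the source. Section \ref{sec: instability} proves Theorem \ref{thm: unstable} and the two equivalences.

\subsection{Literature analysis}
Our starting point is the work of Bansil and Kitagawa \cite{BK}. They fix the points $y_i$ and vary their masses. They prove stability of the cells in measure for any twisted cost, and in Hausdorff distance under Loeper's geometric form of \eqref{MTW}, with constants that grow with $N$. To treat arbitrary targets one must remove this dependence and let the points move. Loeper \cite{Loe} proved that \eqref{MTW} is necessary for continuity of optimal maps, and Theorem \ref{thm: unstable} is an analogue of his theorem for stability.

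Stability near a regular map goes back to Ambrosio and Gigli \cite{Gig}. Gallou\"et, M\'erigot and Thibert \cite{GMT} use \eqref{MTW} to obtain results of that kind for general costs. For the quadratic cost, bounds uniform over all targets were developed in \cite{Ber,MDC,DM}, and M\'erigot \cite{Mer} reached the sharp rate $W_1^{1/4}$. The theory on general manifolds was begun by Kitagawa, Letrouit and M\'erigot \cite{KLM}. Han and Zhu \cite{HZ} prove the rate $W_1^{1/4}$ there. Following Letrouit \cite{Let}, they also construct sources whose $W_2$ exponent is at most $\frac13$, and they note that they do not prove a matching estimate.

The rate $W_2^{1/3}$ and its sharpness appeared in the preprint \cite{OAI}, for uniform measures on convex bodies. It was extended to log-concave sources by Letrouit and Manole \cite{LM}, Ruan \cite{Rua}, and Wang and Wang \cite{WW}. These works concern the quadratic cost and pass through a Lipschitz estimate for potentials, which our proof does not use. The idea of combining semi-discrete computations with displacement concavity is from \cite{OAI}, and a quadratic weight similar to that of Section \ref{sec: cells} appears in \cite{WW}. To our knowledge, neither direction of Corollary \ref{cor: equivalence} was previously known.

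\section{Convexity in exponential coordinates}\label{sec: convexity}
In Sections \ref{sec: convexity}--\ref{sec: maps} we treat two cases together. The \emph{Euclidean case} is that of Theorem \ref{thm: stable}, and there we put $Z_y:=\partial X$. In the \emph{symmetric case}, $X=Y=M$ is as in Theorem \ref{thm: symmetric} with nonnegative curvature, $\mu$ is the normalized volume, $Z_y$ is the cut locus of $y$, and $X_y:=\{p\in T_yM\mid d(y,\exp_yp)=|p|\}$.

In both cases $Z_y$ is closed and null, and $p_y=-\nabla_yc(\cdot,y)$ is defined outside $Z_y$. Its inverse extends to a continuous map $\exp_y:X_y\to X$. The letter $C$ denotes constants depending only on $X$, $Y$, $c$ and $\mu$.

The functions $-c(\cdot,y)$ are uniformly Lipschitz and uniformly locally semiconvex near $X$, and the inverse of $q_x$ is uniformly Lipschitz. Hence, for every choice of points and of $\psi$,
\begin{gather}
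|\nabla\varphi_\psi|\leq C,\qquad |D^2\varphi_\psi|(X)\leq C,\label{eq: BV}\\
d(y,y')\leq C|\nabla_xc(x,y)-\nabla_xc(x,y')|\quad\text{for }x\notin Z_y\cup Z_{y'}.\label{eq: twist}
\end{gather}
Here $|D^2\varphi_\psi|$ is the total variation of the distributional Hessian.

We will use a standard computation, see \cite{KM10}, \cite[Chapter 12]{Vil} and \cite{GK}. Let $x(\theta)$ be a curve along which $p_y$ is affine, and let $g(\theta):=c(x(\theta),y)-c(x(\theta),y')$. Fix $\theta$, put $x=x(\theta)$ and $\zeta=q_x(y')-q_x(y)$, and suppose that the curve $y_s$ given by $q_x(y_s)=q_x(y)+s\zeta$ is defined for $s\in[0,1]$. Then
\begin{align}\label{eq: second derivative}
g'(\theta)=\dot x\cdot\zeta,\qquad g''(\theta)=\int_0^1(1-s)\,\fS_{(x,y_s)}(\dot x,\zeta)\,ds.
\end{align}
Indeed, hold the curve $y_s$ fixed and let
\begin{align*}
P(s):=-\partial_\theta^2c(x(\theta),y_s)=-D_x^2c(x,y_s)(\dot x,\dot x)+q_x(y_s)\cdot\ddot x .
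\end{align*}
Then $g''=P(1)-P(0)$ and $P''(s)=\fS_{(x,y_s)}(\dot x,\zeta)$, while $P'(0)=0$ because $p_y(x(\theta))$ is affine.

\begin{lem}\label{lem: symmetric}
In the symmetric case, $X_y$ is convex, $(p_y)_\#\mu$ is log-concave, and for each $y'$ the function $c(\exp_y\cdot,y)-c(\exp_y\cdot,y')$ is convex on $X_y$.
\end{lem}

For spheres, their products and their Riemannian quotients, the curvature inequality behind this lemma is due to Kim and McCann \cite{KM12}.

\begin{proof}
The universal cover $\tilde M$ is the product of a Euclidean space and a simply connected symmetric space of compact type. We use the standard description in \cite{Hel}. A tangent space of $\tilde M$ is the summand $\mathfrak p$ of a Lie algebra $\mathfrak g=\mathfrak k\oplus\mathfrak p$, in which the Euclidean factor is taken to be central. The metric extends to an $\ad$-invariant inner product on $\mathfrak g$. For $v\in\mathfrak p$, the operator $A_v:=\sqrt{-1}\,\ad_v$ is Hermitian, linear in $v$, and exchanges the complexifications of $\mathfrak k$ and $\mathfrak p$. The Jacobi operator $R(\cdot,v)v$ equals $A_v^2$ on $\mathfrak p$, and it is parallel along the geodesic.

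In a simply connected symmetric space the cut locus is the first conjugate locus \cite{Cri}. Thus the injectivity domain of $\tilde M$ is the convex set $D:=\{v\mid\|A_v\|<\pi\}$. Solving the Jacobi equation gives, for $v\in D$,
\begin{align*}
D^2_xc(x,\exp_xv)=(A_v\cot A_v)|_{\mathfrak p},\qquad \log\det D\exp_x(v)=\frac12\tr\log\frac{\sin A_v}{A_v}.
\end{align*}
The second expression is concave in $v$, because $\log(\sin t/t)$ is concave on $(-\pi,\pi)$. The first is concave as a quadratic form, because inversion is convex on positive definite matrices and
\begin{align*}
t\cot t=1+\sum_{k\geq1}\Big(2-\frac{k\pi}{k\pi-t}-\frac{k\pi}{k\pi+t}\Big).
\end{align*}
Hence $\fS(\xi,\zeta)\geq0$ on $\tilde M$ for all $\xi$ and $\zeta$.

For $\tilde y$, $\tilde y'\in\tilde M$, the function $\frac12|v|^2-\frac12d(\exp_{\tilde y}v,\tilde y')^2$ is locally semiconvex on $D$. Outside a closed null set it is smooth, and there its Hessian is nonnegative by \eqref{eq: second derivative}. It is therefore convex on $\overline D$. Taking a maximum over the lifts of $y'$ shows that
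\begin{align*}
f_{y'}(v):=\tfrac12|v|^2-\tfrac12d(\exp_yv,y')^2
\end{align*}
is convex on $\overline D$, where the distance is now that of $M$. Finally, $X_y=\{v\in\overline D\mid f_y(v)\leq0\}$ is convex, and on this set $f_{y'}$ is the function in the statement.
\end{proof}

In particular, $\mu$ is almost log-concave in both cases.

\begin{prop}\label{prop: convexity}
Let $f:=c(\exp_y\cdot,y)-c(\exp_y\cdot,y')$. If $p_0$, $p_1\in X_y$ satisfy $f(p_0)\leq a_0$ and $f(p_1)\leq a_1$, then for $\theta\in[0,1]$,
\begin{align*}
f((1-\theta)p_0+\theta p_1)\leq a_0+\theta(a_1-a_0)+C\theta\,d(y,y')\,|a_1-a_0|.
\end{align*}
\end{prop}

\begin{proof}
The symmetric case follows from Lemma \ref{lem: symmetric}. In the Euclidean case, split $\zeta$ into components parallel and orthogonal to $\xi$. Then \eqref{MTW} gives $\fS(\xi,\zeta)\geq-C|\xi||\zeta||\xi\cdot\zeta|$. By \eqref{eq: second derivative}, the function $g(\theta):=f((1-\theta)p_0+\theta p_1)$ satisfies $g''\geq-k|g'|$ with $k=Cd(y,y')$.

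Let $u$ be the monotone solution of $u''=-k|u'|$ with $u(0)=a_0$ and $u(1)=a_1$. Then $(g-u)''\geq-k|(g-u)'|$, so $g\leq u$ by the maximum principle. Since $u'(0)-u'(\theta)\leq k|a_1-a_0|$ for all $\theta$, we have $u'(0)\leq a_1-a_0+k|a_1-a_0|$. Concavity gives $u(\theta)\leq a_0+\theta u'(0)$, which finishes the proof.
\end{proof}

\section{The flux between Laguerre cells}\label{sec: flux}
Fix distinct points $y_1,\dots,y_N$ and put $f_{ij}:=c(\cdot,y_i)-c(\cdot,y_j)$, so that
\begin{align*}
\Lag_i(\psi)=\{x\in X\mid f_{ij}(x)\leq\psi^j-\psi^i\text{ for all }j\}.
\end{align*}
For $i\neq j$, let $F_{ij}(\psi)$ be the set of points outside $\bigcup_lZ_{y_l}$ that lie in the $i$th and $j$th cells and in no other.

\begin{lem}\label{lem: derivative}
For every $\psi$,
\begin{align}\label{eq: jumps}
\sum_{i\neq j}\int_{F_{ij}(\psi)}|\nabla f_{ij}|\,\rho\,d\Hn\leq C.
\end{align}
For bounded Borel $k$, the function $G^i_k(\psi):=\int_{\Lag_i(\psi)}k\,d\mu$ is Lipschitz, and for a.e.\ $\psi$ it is differentiable with
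\begin{align}\label{eq: derivative}
DG^i_k(\psi)w=\sum_{j\neq i}(w^j-w^i)\int_{F_{ij}(\psi)}\frac{k\rho}{|\nabla f_{ij}|}\,d\Hn .
\end{align}
\end{lem}

Formula \eqref{eq: derivative} is an almost everywhere version of the one in \cite{KMT}. The Lipschitz constant depends on the points, and it will not enter our estimates.

\begin{proof}
Near a point of $F_{ij}$, the function $\varphi_\psi$ is the maximum of two $C^2$ functions whose gradients differ by $\nabla f_{ij}\neq0$. So the restriction of $|D^2\varphi_\psi|$ to $F_{ij}$ is $|\nabla f_{ij}|\Hn$. The sets $F_{ij}$ with $i<j$ are disjoint, and \eqref{eq: jumps} follows from \eqref{eq: BV}.

Apply \eqref{eq: jumps} to the two points $y_i$, $y_j$ alone. With \eqref{eq: twist}, it shows that all level sets of $f_{ij}$ have $\Hn$-measure at most $C/d(y_i,y_j)$ outside $Z_{y_i}\cup Z_{y_j}$. By the coarea formula, the indicator function of $\Lag_i(\psi)$ is then Lipschitz in each $\psi^j$, $j\neq i$, with values in $L^1(\mu)$. The same formula gives the stated partial derivatives almost everywhere. Here ties with a third index $l$ can be ignored: with the other coordinates fixed, they have positive $\Hn$-measure for at most countably many $\psi^l$. We conclude by Rademacher's theorem and the invariance of the cells under adding a constant to all $\psi^j$.
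\end{proof}

From now on write $w:=\psi_1-\psi_0$, $\psi_t:=\psi_0+tw$ and $I:=I(\psi_0,\psi_1)$. Suppose $w$ and finitely many functions $k$ are given, always including $k=1$. We call $\psi_0$ \emph{generic} if, for a.e.\ $t\in[0,1]$, all the corresponding $G^i_k$ are differentiable at $\psi_t$ and satisfy \eqref{eq: derivative} there. By Fubini's theorem almost every $\psi_0$ is generic. Define
\begin{align*}
\ell_i(t):=\sum_{j\neq i}|w^j-w^i|\int_{F_{ij}(\psi_t)}\rho\,d\Hn .
\end{align*}
This is the rate at which mass crosses the boundary of the $i$th cell, weighted by the jump $|\nabla f_{ij}|$.

\begin{prop}\label{prop: flux}
For generic $\psi_0$,
\begin{align}\label{eq: flux}
\sum_i\int_0^1\ell_i(t)\,dt\leq C\sqrt I .
\end{align}
For all $\psi_0$, $\psi_1$ and $t\in[0,1]$,
\begin{align}\label{eq: L1}
\|\nabla\varphi_{\psi_t}-\nabla\varphi_{\psi_0}\|_{L^1(\mu)}\leq C\sqrt I .
\end{align}
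\end{prop}

\begin{proof}
Use \eqref{eq: derivative} with $k=1$ and symmetrize in $i$ and $j$. This gives
\begin{align*}
I=-\int_0^1\frac d{dt}\langle G(\psi_t),w\rangle\,dt=\frac12\int_0^1\sum_{i\neq j}(w^j-w^i)^2\int_{F_{ij}(\psi_t)}\frac{\rho}{|\nabla f_{ij}|}\,d\Hn\,dt.
\end{align*}
So \eqref{eq: flux} follows from \eqref{eq: jumps} and the Cauchy--Schwarz inequality.

Next fix a bounded Borel vector field $b$, and let $k_i:=|\nabla_xc(\cdot,y_i)+b|$. Then
\begin{align*}
E(\psi):=\sum_iG^i_{k_i}(\psi)=\|\nabla\varphi_\psi-b\|_{L^1(\mu)},\qquad |k_i-k_j|\leq|\nabla f_{ij}|.
\end{align*}
Symmetrizing \eqref{eq: derivative} again, we find $|\frac d{dt}E(\psi_t)|\leq\frac12\sum_i\ell_i(t)$. Hence $|E(\psi_t)-E(\psi_0)|\leq C\sqrt I$ for generic $\psi_0$, and by continuity for all $\psi_0$. The constant does not depend on $b$, so we may now choose $b=\nabla\varphi_{\psi_0}$.
\end{proof}

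\section{Stability of Laguerre cells}\label{sec: cells}
In this section we prove Theorem \ref{thm: cells}. When a cell travels a long way between $t=0$ and $t=1$, a strictly concave weight has an excess on it at intermediate times. The cells partition $X$, so the total excess must be small.

In the Euclidean case fix $x_*\in X$ and put $o_y:=p_y(x_*)$. In the symmetric case put $o_y:=0$. With $\Delta$ from Definition \ref{def: LC}, let
\begin{align*}
h(x,y):=\Delta^2-|p_y(x)-o_y|^2\in[0,\Delta^2].
\end{align*}
This function is Lipschitz in $y$, uniformly in $x$. In the symmetric case it equals $\Delta^2-d(x,y)^2$.

Assume that $\psi_0$ is generic for the functions $1$ and $h(\cdot,y_i)$. In the next two lemmas we fix $i$ and abbreviate
\begin{align*}
G(t):=G^i(\psi_t),\qquad H(t):=\int_{\Lag_i(\psi_t)}h(x,y_i)\,d\mu,\qquad \bar h(t):=\frac{H(t)}{G(t)},
\end{align*}
as well as $\ell:=\ell_i$ and $W(t,r):=W_2(\mu_{i,\psi_t},\mu_{i,\psi_r})$. We suppose $m:=\min(G(0),G(1))>0$.

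\begin{lem}\label{lem: tangent}
For $r\in\{0,1\}$ and a.e.\ $t\in(0,1)$ with $G(t)>0$,
\begin{align}
(r-t)G'(t)+C|r-t|\ell(t)&\geq G(t)\Big(\log\frac m{G(t)}-\frac12\Big),\label{eq: tangent G}\\
(r-t)H'(t)+C\ell(t)&\geq H(t)\log\frac m{G(t)}+G(t)\Big(\bar h(r)-\bar h(t)+\frac12W(t,r)^2\Big).\label{eq: tangent H}
\end{align}
\end{lem}

\begin{proof}
We work in the coordinate $p=p_{y_i}$, in which $\mu=e^{-V}dp$. Let $S$ be the optimal map for the quadratic cost from $\mu_{i,\psi_t}$ to $\mu_{i,\psi_r}$, and let $S_\theta(p):=(1-\theta)p+\theta S(p)$. Define $e\in\R^N$ by $e^j:=d(y_i,y_j)|w^j-w^i|$. Proposition \ref{prop: convexity}, applied to each $f_{ij}$, shows that $S_\theta$ maps almost all of $\Lag_i(\psi_t)$ into $\Lag_i(\psi_t+\theta w')$, where
\begin{align*}
w':=(r-t)w+C|r-t|e .
\end{align*}

By \cite{McC97}, $S_\theta$ is injective on a set of full measure and obeys the change of variables formula with its Alexandrov differential. Moreover, almost everywhere,
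\begin{align*}
e^{-V(S)}\det DS=\frac{G(r)}{G(t)}e^{-V},\qquad \det DS_\theta\geq(\det DS)^\theta .
\end{align*}
Almost log-concavity gives $V(S_\theta)\leq(1-\theta)V+\theta V(S)+\theta|S-p|^2/(2\Delta^2)$. Therefore, for $k=1$ and for $k=h(\cdot,y_i)$,
\begin{align*}
G^i_k(\psi_t+\theta w')\geq\Big(\frac{m}{G(t)}\Big)^\theta\int_{\Lag_i(\psi_t)}k(S_\theta)\,e^{-\theta|S-p|^2/(2\Delta^2)}\,d\mu .
\end{align*}
Equality holds at $\theta=0$, so we may compare the right derivatives there. By \eqref{eq: derivative} and \eqref{eq: twist} we have $DG^i_k(\psi_t)e\leq C\ell(t)$. Hence
\begin{align*}
(r-t)\frac d{dt}G^i_k(\psi_t)+C|r-t|\ell(t)\geq\int_{\Lag_i(\psi_t)}\Big(k\log\frac m{G(t)}+\nabla_p k\cdot(S-p)-\frac{k|S-p|^2}{2\Delta^2}\Big)d\mu .
\end{align*}
For $k=1$ this gives \eqref{eq: tangent G}, since $|S-p|\leq\Delta$. For $k=h(\cdot,y_i)$ we have $k\leq\Delta^2$ and $\nabla_p k\cdot(S-p)=k(S)-k(p)+|S-p|^2$, which gives \eqref{eq: tangent H}.
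\end{proof}

Proposition \ref{prop: convexity} is only an approximate convexity, so it does not prevent a cell from nearly vanishing at intermediate times. The next proof shows that this requires a flux comparable to the mass of the cell.

\begin{lem}\label{lem: one cell}
We have
\begin{align*}
\frac m2\big(\bar h(0)+\bar h(1)\big)+\frac m{12}W(0,1)^2\leq\int_0^1\big(H(t)+C\ell(t)\big)\,dt .
\end{align*}
\end{lem}

\begin{proof}
Suppose first that $G(t)<m/4$ for some $t$. Where $0<G<m/2$, the right side of \eqref{eq: tangent G} is nonnegative. Taking both values of $r$ gives $|G'|\leq C\ell$ a.e.\ on this set. The Lipschitz function $G$ crosses the interval $(m/4,m/2)$, so $m\leq C\int_0^1\ell\,dt$. The left side of the claim is at most $2\Delta^2m$, and we are done.

Suppose now that $G\geq m/4$ on $[0,1]$. Add the inequalities \eqref{eq: tangent H} for $r=0$ and $r=1$ with weights $1-t$ and $t$. The terms containing $H'$ cancel, and the triangle inequality gives
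\begin{align*}
(1-t)W(t,0)^2+tW(t,1)^2\geq t(1-t)W(0,1)^2 .
\end{align*}
Multiplying by $m/G(t)\leq4$, we obtain
\begin{align*}
m\big((1-t)\bar h(0)+t\bar h(1)\big)+\frac m2t(1-t)W(0,1)^2\leq m\Big(1+\log\frac{G(t)}m\Big)\bar h(t)+C\ell(t).
\end{align*}
The first term on the right is at most $G(t)\bar h(t)=H(t)$. Integration in $t$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cells}]
For fixed $w$, both sides are continuous in $\psi_0$, because the indicator functions of the cells are continuous in $L^1(\mu)$. So we may take $\psi_0$ generic. Restore the index $i$, and let
\begin{align*}
Q(t):=\sum_iH_i(t)=\int_Xh(x,T_{\psi_t}(x))\,d\mu .
\end{align*}
Since $h$ is Lipschitz in $y$, \eqref{eq: twist} and \eqref{eq: L1} give $|Q(t)-Q(0)|\leq C\sqrt I$. For $r=0,1$ we also have
\begin{align*}
m_i\bar h_i(r)\geq H_i(r)-\Delta^2|G^i(\psi_0)-G^i(\psi_1)| .
\end{align*}
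This inequality and Lemma \ref{lem: one cell} remain true when $m_i=0$, with left sides equal to zero. Summing over $i$,
\begin{align*}
\frac1{12}\sum_im_iW_i(0,1)^2\leq\int_0^1Q\,dt-\frac{Q(0)+Q(1)}2+\Delta^2\|G(\psi_0)-G(\psi_1)\|_1+C\sum_i\int_0^1\ell_i\,dt .
\end{align*}
The theorem follows from \eqref{eq: flux}.
\end{proof}

\section{One-third stability of optimal maps}\label{sec: maps}
We now let the target points move. The derivative of $\mathcal C(\mu,\nu)$ in the source is given by the potential, and its derivative in the target points is given by the barycenters of the cells. We will estimate a mixed difference of $\mathcal C$ in these two ways. The perturbation of the source is built from the following approximation.

\begin{lem}\label{lem: mollify}
Let $b$ be a vector field on $X$ with $|b|\leq C$ and $|Db|(X)\leq C$, and let $0<a\leq1$. There is a smooth vector field $g$, compactly supported in the interior of $X$, such that
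\begin{align*}
|g|\leq C,\qquad \|g-b\|_{L^1}\leq Ca,\qquad |\dv g|\leq C/a,\qquad \|\dv g\|_{L^1}\leq C .
\end{align*}
\end{lem}

\begin{proof}
In the Euclidean case $X$ is a diffeomorphic image of a convex body, so the points within $3a$ of $\partial X$ have volume at most $Ca$. Multiply $b$ by a $\frac1a$-Lipschitz cutoff that vanishes within $2a$ of $\partial X$ and equals one beyond distance $3a$. This changes $b$ by at most $Ca$ in $L^1$ and keeps its total variation bounded. Mollification at scale $a$ then gives $g$. In the symmetric case, use a fixed finite partition of unity and mollify in charts at a scale comparable to $a$.
\end{proof}

Given such $g$, put $f:=-\kappa a\rho^{-1}\dv g$ and $\mu^+:=(1+f)\mu$. The constant $\kappa>0$ is chosen, independently of $a$, so that $|f|\leq\frac12$. Then $\mu^+$ is a probability measure, and
\begin{align}\label{eq: f}
\|f\|_{L^1(\mu)}\leq Ca,\qquad \int_Xuf\,d\mu=\kappa a\int_Xg\cdot\nabla u\,dx\quad\text{for Lipschitz }u .
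\end{align}

\begin{prop}\label{prop: source}
Let $\nu=\sum_i\lambda^i\delta_{y_i}$ be a probability measure with distinct $y_i$ and $\lambda^i>0$. Let $\psi$ and $\psi^+$ be optimal dual vectors for the two sources, that is, $\mu(\Lag_i(\psi))=\mu^+(\Lag_i(\psi^+))=\lambda^i$. Then
\begin{gather}
\Big|\mathcal C(\mu^+,\nu)-\mathcal C(\mu,\nu)+\int_X\varphi_\psi f\,d\mu\Big|\leq Ca^2,\label{eq: expansion}\\
\sum_i\frac1{\lambda^i}\Big|\int_{\Lag_i(\psi^+)}p_{y_i}\,d\mu^+-\int_{\Lag_i(\psi)}p_{y_i}\,d\mu\Big|^2\leq Ca.\label{eq: moments}
\end{gather}
\end{prop}

\begin{proof}
Let $R(x,y_i):=c(x,y_i)+\varphi_\psi(x)+\psi^i\geq0$, which vanishes on the graph of $T_\psi$. Define $R^+$ in the same way from $\psi^+$. Then
\begin{align*}
B&:=\int R^+(x,T_\psi x)\,d\mu=\int(\varphi_{\psi^+}-\varphi_\psi)\,d\mu+\langle\psi^+-\psi,\lambda\rangle,\\
B^+&:=\int R(x,T_{\psi^+}x)\,d\mu^+=\int(\varphi_\psi-\varphi_{\psi^+})\,d\mu^++\langle\psi-\psi^+,\lambda\rangle .
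\end{align*}
Write $I=I(\psi,\psi^+)$. Adding these identities and using \eqref{eq: f} and \eqref{eq: L1}, we get
\begin{align*}
B+B^+=\int(\varphi_\psi-\varphi_{\psi^+})f\,d\mu\leq Ca\sqrt I .
\end{align*}
On the other hand $I=B+\int R(x,T_{\psi^+}x)\,d\mu\leq B+2B^+$, since $\mu\leq2\mu^+$. It follows that $I\leq Ca^2$, and then $B^+\leq Ca^2$. The expression inside the absolute value in \eqref{eq: expansion} equals $B^+$, which proves the first claim.

Let $\omega_i:=\int_{\Lag_i(\psi^+)}|f|\,d\mu$. Then
\begin{align*}
|G^i(\psi^+)-\lambda^i|\leq\omega_i\leq\lambda^i,\qquad G^i(\psi^+)\geq\tfrac23\lambda^i,\qquad \sum_i\omega_i\leq Ca .
\end{align*}
The barycenters of two measures differ by at most their $W_2$ distance, and $p_{y_i}$ is bounded. So the $i$th difference of integrals in \eqref{eq: moments} has norm at most $\lambda^iW_2(\mu_{i,\psi},\mu_{i,\psi^+})+C\omega_i$. By Theorem \ref{thm: cells}, the left side of \eqref{eq: moments} is at most $C(\sum_i\omega_i+\sqrt I)\leq Ca$.
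\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: stable}, and of stability in Theorem \ref{thm: symmetric}]
Optimal maps converge in measure when the targets converge weakly \cite[Corollary 5.23]{Vil}. It therefore suffices to treat finitely supported $\nu_0$ and $\nu_1$. We may also assume $0<W\leq1$, where $W:=W_2(\nu_0,\nu_1)$.

Let $\varphi_0$ and $\varphi_1$ be the potentials $\varphi_\psi$ given by optimal dual vectors for $(\mu,\nu_0)$ and $(\mu,\nu_1)$. By \eqref{eq: BV}, Lemma \ref{lem: mollify} applies with
\begin{align*}
b:=\nabla\varphi_1-\nabla\varphi_0,\qquad a:=W^{2/3}.
\end{align*}
Let $f$ and $\mu^+$ be as above.

Write a $W_2$-optimal coupling of the targets as $\sum_i\lambda^i\delta_{(y_i(0),y_i(1))}$, with distinct pairs and $\lambda^i>0$. Join each pair by a curve $y_i(s)$ in $Y$. We use a segment in the chart $q_{x_*}$ in the Euclidean case, and a minimizing geodesic in the symmetric case. Then $\sum_i\lambda^i|\dot y_i(s)|^2\leq CW^2$, and the points $y_i(s)$ are distinct for all but finitely many $s$. Let $\nu_s:=\sum_i\lambda^i\delta_{y_i(s)}$.

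The function $s\mapsto\mathcal C(\mu,\nu_s)$ is Lipschitz. Consider a point $s\in(0,1)$ of differentiability at which the $y_i(s)$ are distinct, and let $\Lag_i$ be the optimal cells there. The function $s'\mapsto\sum_i\int_{\Lag_i}c(x,y_i(s'))\,d\mu$ touches $\mathcal C(\mu,\nu_{s'})$ from above at $s$. Hence
\begin{align*}
\frac d{ds}\mathcal C(\mu,\nu_s)=-\sum_i\dot y_i(s)\cdot\int_{\Lag_i}p_{y_i(s)}\,d\mu .
\end{align*}
The same holds for $\mu^+$. By \eqref{eq: moments} and the Cauchy--Schwarz inequality, the derivative of $\mathcal C(\mu^+,\nu_s)-\mathcal C(\mu,\nu_s)$ is bounded by $C\sqrt a\,W$. Integrate in $s$ and apply \eqref{eq: expansion} to $\nu_0$ and $\nu_1$. This yields
\begin{align*}
\int_X(\varphi_1-\varphi_0)f\,d\mu\leq Ca^2+C\sqrt a\,W\leq Ca^2 .
\end{align*}
By \eqref{eq: f} and Lemma \ref{lem: mollify}, the left side is at least $\kappa a(\int_X|b|^2dx-Ca)$. Thus $\int_X|b|^2dx\leq Ca$. Finally, \eqref{eq: twist} gives $d(T_{\nu_0},T_{\nu_1})\leq C|b|$ almost everywhere, so
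\begin{align*}
\int_Xd(T_{\nu_0},T_{\nu_1})^2\,d\mu\leq CW^{2/3},
\end{align*}
as required.
\end{proof}

\section{Instability without the MTW condition}\label{sec: instability}
In this section we assume only the hypotheses of Theorem \ref{thm: unstable}.

The idea is as follows. When \eqref{MTW} fails, a cell of $\bar y$ can have many components. We arrange $N$ tiny components, alternately on the left and on the right, between two components of fixed size. We then split $\bar y$ into a cluster of points, each of which owns one component and is almost tied for the next. Moving each point by $\eps$ towards the next component drives mass along the whole chain. The gains add up to $N\eps$ per unit mass, while the $W_2$ distance grows only like $\sqrt N$. The mass must return through a distant target point, and this changes the map.

\subsection{Coordinates and parameters}
Use coordinates on $Y$ with $\bar y=0$, taken to be normal coordinates in the Riemannian case. Put
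\begin{align*}
p(x):=p_{\bar y}(x)-p_{\bar y}(\bar x),\qquad m_y(x):=c(x,\bar y)-c(x,y)-c(\bar x,\bar y)+c(\bar x,y).
\end{align*}
On the cut locus, $p_{\bar y}(x)$ denotes the initial velocity of any minimizing geodesic from $\bar y$ to $x$. The map $p$ is bounded, and $m_y(x)$ is Lipschitz in $y$ with $m_0=0$. By semiconcavity of $c$ in $y$,
\begin{align}\label{eq: global}
m_y(x)\geq y\cdot p(x)-C|y|^2\quad\text{for all }x\in X\text{ and small }y .
\end{align}
For small $r_0$, the set $\mathbb B:=\{x\in X\mid|p(x)|\leq2r_0\}$ is a small neighborhood of $\bar x$ on which $p$ is a coordinate. We identify it with a ball. On $\mathbb B$ the measure $\mu$ is comparable to $dp$, and
\begin{align}\label{eq: local}
m_y(p)=y\cdot p+r_y(p),\qquad \|r_y\|_{C^2(\mathbb B)}\leq C|y|^2,\qquad |\nabla_yr_y|\leq C|y| .
\end{align}

Choose $\xi\cdot\zeta=0$ with $\fS_{(\bar x,\bar y)}(\xi,\zeta)<0$. After scaling $\zeta$ to be small, define $y^+\neq\bar y$ by $q_{\bar x}(y^+)=q_{\bar x}(\bar y)+\zeta$, and let $m_+:=m_{y^+}$. Then $\nabla m_+(0)\neq0$. By \eqref{eq: second derivative}, there is a direction in the $p$ coordinates in which the first derivative of $m_+$ at $0$ vanishes and the second is negative.

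Apply the same orthogonal transformation to $p$ and $y$, so that this direction is $e_1$ and $\nabla m_+(0)$ is a positive multiple of $e_n$. Write $p=(t,z,p_n)$ with $z\in\R^{n-2}$. After decreasing $r_0$, we have $\partial_nm_+>0$ on $\mathbb B$, and $m_+$ is comparable to $p_n-g(t,z)$, with the same sign. Here $g$ is $C^2$, with $g(0)=0$, $\nabla g(0)=0$ and $g_{tt}(0)>0$. For large $K$, small $\kappa>0$ and a still smaller $r_0$, it follows that
\begin{align}\label{eq: wall}
D^2\big(g(t,z)+K|z|^2\big)\geq2\kappa\,\mathrm{Id}\quad\text{for }|(t,z)|\leq r_0 .
\end{align}
This is our only use of the failure of \eqref{MTW}.

Fix $\theta\in(0,1)$. For a large integer $N$, set
\begin{align*}
\sigma:=N^{-1-2\theta},\qquad \eps:=\sigma^{n+1}/N,\qquad \eta:=\eps N^{1+\theta},\qquad \delta:=\sigma^{n+1}N^{-\theta}.
\end{align*}
Since $n\geq2$, as $N\to\infty$ we have
\begin{align}\label{eq: parameters}
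N\eta=o(\sigma^2),\quad (N\eta)^2=o(\eta\sigma),\quad \eta\sigma=o(\eps),\quad \eps=o(\eta/N),\quad \delta=o(N\eps).
\end{align}
Below, all constants are independent of $N$, including those implicit in $\lesssim$ and $\gtrsim$.

\subsection{A cell with many components}
Fix a small $H>0$. Put $H_0:=H$, $H_{N+1}:=4H$, and $H_j:=(2+j/N)H$ for $1\leq j\leq N$. Let $t_j$ be the solution of $g(t_j,0)=H_j$ with sign $(-1)^j$, and let $\gamma_j:=(t_j,0,H_j)$. For small $H$ these points exist and satisfy $|\gamma_j|<r_0/2$. We have $|t_j|\gtrsim1$, distinct $t_j$ are at distance $\gtrsim1/N$, and each of $t_0$, $t_{N+1}$ is at distance $\gtrsim1$ from all the others.

Let $\omega\geq0$ be a smooth function, positive exactly on $(-1,1)$, with $|\omega''|\leq\kappa$. Put $\sigma_j:=\sigma$ for $1\leq j\leq N$, and let $\sigma_0=\sigma_{N+1}$ be a small constant. Define
\begin{gather*}
\beta(t):=\sum_{j=0}^{N+1}\sigma_j^2\,\omega\Big(\frac{t-t_j}{\sigma_j}\Big),\qquad \Lambda(p):=g(t,z)+K|z|^2-\beta(t)-p_n,\\
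\Omega:=\{p\mid |p|\leq r_0,\ \Lambda(p)\leq0\}.
\end{gather*}
The summands of $\beta$ have disjoint supports, so $|\beta''|\leq\kappa$. The set $\Omega\cap\{m_+<0\}$ is the disjoint union of the sets
\begin{align*}
B_j:=\{|t-t_j|<\sigma_j,\ K|z|^2-\beta(t)\leq p_n-g(t,z)<0\},\qquad 0\leq j\leq N+1 .
\end{align*}
Each $B_j$ lies in the ball $U_j$ of center $\gamma_j$ and radius $C_1\sigma_j$, where $C_1$ does not depend on $\sigma_0$. We choose $\sigma_0$ so that also $C_1\sigma_0\leq\min(H/2,r_0/4)$.

For $1\leq j\leq N$ we have $\mu(B_j)\lesssim\sigma^{n+1}$. The subset
\begin{align*}
B_j^\circ:=\{|t-t_j|\leq\sigma/2,\ K|z|^2\leq\beta/4,\ -\beta/2\leq p_n-g\leq-\beta/4\}
\end{align*}
has measure $\gtrsim\sigma^{n+1}$. On it we have $-m_+\gtrsim\sigma^2$ and $-\Lambda\gtrsim\sigma^2$, and hence $\dist(\cdot,\partial\Omega)\gtrsim\sigma^2$.

\begin{lem}\label{lem: carve}
There is a function $M$ on $X$ such that $M>0$ outside $\Omega$ and $-M\gtrsim\dist(\cdot,\partial\Omega)$ in $\Omega$. It is the maximum of a compact family of functions $m_y-\mathrm{const}$, with $y\in Y$ and $|y|\gtrsim1$.
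\end{lem}

\begin{proof}
We first check that $\Omega$ is uniformly convex. That is, if $q\in\partial\Omega$ and $\bn$ is an outer unit normal at $q$, then
\begin{align}\label{eq: uniform convexity}
\bn\cdot(q-p)\gtrsim|p-q|^2\quad\text{for }p\in\Omega .
\end{align}
This is clear for normals to the sphere $|q|=r_0$. If $\Lambda(q)=0$, let $u:=\nabla\Lambda(q)\cdot(q-p)$, and use primes for the first $n-1$ coordinates. By \eqref{eq: wall} we have $u\geq\frac\kappa2|p'-q'|^2$. Also $|p_n-q_n|\leq u+C|p'-q'|$ and $u\leq C$, so $|p-q|^2\lesssim u$. As $|\nabla\Lambda|\leq C$, this proves \eqref{eq: uniform convexity} for the normal to $\{\Lambda=0\}$. Any other unit normal is a nonnegative combination of these two, with coefficients summing to at least one.

Fix a small $s>0$. By \eqref{eq: local} and the inverse function theorem, for each $(q,\bn)$ there is $y=s\bn+O(s^2)$, depending continuously on $(q,\bn)$, with $\nabla m_y(q)=s\bn$. Let $M_{q,\bn}:=m_y-m_y(q)$ and $M:=\max_{q,\bn}M_{q,\bn}$. On $\mathbb B$,
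\begin{align*}
|M_{q,\bn}(p)-s\,\bn\cdot(p-q)|\leq Cs^2|p-q|^2 .
\end{align*}
For $p\in\Omega$ and small $s$, \eqref{eq: uniform convexity} gives $M_{q,\bn}(p)\leq\frac s2\bn\cdot(p-q)\leq-\frac s2\dist(p,\partial\Omega)$.

For $x\notin\Omega$, let $q$ be the point of $\Omega$ nearest to $p(x)$, and let $\bn$ point from $q$ to $p(x)$. If $x\in\mathbb B$, the last display gives $M_{q,\bn}(x)>0$. Otherwise \eqref{eq: global} gives $M_{q,\bn}(x)\geq sr_0-Cs^2>0$.
\end{proof}

We now split $\bar y$ into a cluster. For $1\leq l\leq N$ let $\tau_l:=H_l-(C_1+1)\sigma$, and for $0\leq k\leq N$ define
\begin{align*}
y_k:=k\eta e_n,\qquad L_k:=m_{y_k}-\eta\sum_{l=1}^k\tau_l-C_2N\eta .
\end{align*}
The constant $C_2$ is chosen so that $-2C_2N\eta\leq L_k<0$ on $X$. Write $j^*:=\min(j,N)$.

\begin{lem}\label{lem: order}
On $U_j$, the function $L_{j^*}$ is strictly larger than every other $L_k$, and
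\begin{align*}
L_{j^*}-L_k\gtrsim\frac\eta N|j-k|\quad\text{for }k\notin\{j-1,j\}.
\end{align*}
If $1\leq j\leq N$, then also $L_j-L_{j-1}\lesssim\eta\sigma$ on $U_j$.
\end{lem}

\begin{proof}
By \eqref{eq: local} and \eqref{eq: parameters}, for $k'<k$ we have, uniformly on $\mathbb B$,
\begin{align*}
L_k-L_{k'}=\eta\sum_{l=k'+1}^k(p_n-\tau_l)+o(\eta\sigma).
\end{align*}
On $U_j$, the term $p_n-\tau_l$ is at least $H/(2N)$ if $l<j$, and at most $-H/(2N)$ if $l>j$. If $l=j$, it lies in $[\sigma,(2C_1+1)\sigma]$. All the claims follow.
\end{proof}

Let $\phi:=\max(m_+,M,L_0,\dots,L_N)$. This is a maximum of functions $m_y-\mathrm{const}$. Let $T_0(x)$ be a Borel choice of a point $y$ attaining it, and put $\nu_0:=(T_0)_\#\mu$. The function
\begin{align*}
R(x,y):=\phi(x)-m_y(x)+\max_X(m_y-\phi)
\end{align*}
is nonnegative and vanishes on the graph of $T_0$. It differs from $c$ by a function of $x$ plus a function of $y$. Hence $T_0=T_{\nu_0}$.

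Write $\mathcal Y:=\{y_0,\dots,y_N\}$ and $A:=T_0^{-1}(\mathcal Y)$. Since $\phi<0$ on $A$, we have $A\subset\bigcup_jB_j$. Lemma \ref{lem: order} then gives $T_0=y_{j^*}$ on $A\cap B_j$. In particular,
\begin{align}\label{eq: small masses}
\nu_0(\{y_k\})\lesssim\sigma^{n+1}\quad\text{for }1\leq k\leq N-1 .
\end{align}
Since $N\eta=o(\sigma^2)$, we also have $B_j^\circ\subset A$ for $1\leq j\leq N$.

For $j\in\{0,N+1\}$, the point $\gamma_j$ lies in $\Omega$ at distance $\gtrsim1$ from $\partial\Omega$. On a ball of fixed radius about $\gamma_j$ we therefore have
\begin{align}\label{eq: ends}
\phi=\max(m_+,L_{j^*}),\qquad \|L_{j^*}\|_{C^1}=o(1),\qquad m_+(\gamma_j)=0,\qquad \partial_nm_+\gtrsim1 .
\end{align}
So $m_+$ and all the $L_k$ touch $\phi$. It follows that $R(\cdot,y^+)=\phi-m_+$ and $R(\cdot,y_k)=\phi-L_k$.

\subsection{Perturbation of the target}
Define $\iota(y_k):=y_k+(-1)^{k+1}\eps e_1$ for $1\leq k\leq N-1$, and let $\iota$ fix every other point. It is injective on the range of $T_0$. Put $\nu_1:=\iota_\#\nu_0$. By \eqref{eq: small masses},
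\begin{align}\label{eq: W small}
W_2(\nu_0,\nu_1)^2\lesssim N\eps^2\sigma^{n+1}=\sigma^{3(n+1)}/N .
\end{align}
For maps $S$ with $S_\#\mu=\nu_0$, let
\begin{align*}
J(S):=\int_X\big(E(x,Sx)-R(x,Sx)\big)\,d\mu,\qquad E(x,y):=m_{\iota(y)}(x)-m_y(x).
\end{align*}
The transport cost of $\iota\circ S$ is a constant minus $J(S)$. Therefore $T_{\nu_1}=\iota\circ S_1$, where $S_1$ maximizes $J$.

We have $|E|\lesssim\eps$ everywhere. For $1\leq k\leq N-1$ put $E_k(t):=(-1)^{k+1}\eps t$ and $\varrho_k:=C_3\eps\sigma$. For $k\in\{0,N\}$ put $E_k:=0$ and $\varrho_k:=0$. If $C_3$ is large, then \eqref{eq: local} and \eqref{eq: parameters} give
\begin{align}\label{eq: E}
|E(\cdot,y_k)-E_k(t_j)|\leq\varrho_k\quad\text{on }B_j,\text{ for }j\in\{k,k+1\}.
\end{align}
The first lemma below circulates a mass $\delta$ along the chain. The second shows that any comparable gain must move mass into or out of the cluster.

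\begin{lem}\label{lem: gain}
$J(S_1)-J(T_0)\gtrsim N\eps\delta$.
\end{lem}

\begin{proof}
Since $\delta=o(\sigma^{n+1})$, there are sets $D_j\subset B_j^\circ$ with $\mu(D_j)=\delta$ for $1\leq j\leq N$. By \eqref{eq: ends}, there is a set $D_0$ of measure $\delta$ near $\gamma_0$ on which $0<L_0-m_+\lesssim\delta$. In the same way, there is a set $D_{N+1}$ of measure $\delta$ near $\gamma_{N+1}$ on which $0<m_+-L_N\lesssim\delta$. Then $T_0=y_j$ on $D_j$ for $j\leq N$, and $T_0=y^+$ on $D_{N+1}$.

Let $S:=y_{j-1}$ on $D_j$ for $1\leq j\leq N+1$, let $S:=y^+$ on $D_0$, and let $S:=T_0$ elsewhere. Then $S_\#\mu=\nu_0$. By Lemma \ref{lem: order} and \eqref{eq: parameters},
\begin{align*}
\int R(x,Sx)\,d\mu\lesssim N\delta\eta\sigma+\delta^2=o(N\eps\delta).
\end{align*}
For $1\leq k\leq N-1$ we have $E_k(t_{k+1})-E_k(t_k)=\eps(|t_{k+1}|+|t_k|)\gtrsim\eps$. So \eqref{eq: E} gives
\begin{align*}
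\int\big(E(x,Sx)-E(x,T_0x)\big)\,d\mu\geq\delta\sum_{k=1}^{N-1}\big(E_k(t_{k+1})-E_k(t_k)-2\varrho_k\big)\gtrsim N\eps\delta .
\end{align*}
The claim follows from $J(S_1)\geq J(S)$.
\end{proof}

\begin{lem}\label{lem: certificate}
Let $A_1:=S_1^{-1}(\mathcal Y)$. Then $J(S_1)-J(T_0)\leq CN\eps\,\mu(A\triangle A_1)+o(N\eps\delta)$.
\end{lem}

\begin{proof}
Put $v_0:=0$, and for $0\leq k\leq N$ define
\begin{align*}
v_{k+1}:=v_k+E_k(t_{k+1})-E_k(t_k),\qquad u_k:=E_k(t_k)-v_k .
\end{align*}
These numbers are $O(N\eps)$. We have $v_j+u_k=E_k(t_j)$ for $j\in\{k,k+1\}$, and $|v_j+u_k|\lesssim\eps|j-k|$ for all other $j$. We claim that on $A\cap B_j$, for every $k$,
\begin{align}\label{eq: certificate}
E(\cdot,y_k)-R(\cdot,y_k)\leq v_j+u_k+\varrho_k .
\end{align}
For $j\in\{k,k+1\}$ this follows from \eqref{eq: E} and $R\geq0$. Otherwise $R(\cdot,y_k)\gtrsim\eta|j-k|/N$ by Lemma \ref{lem: order}. This dominates all the other terms, because $\eps=o(\eta/N)$.

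Let $v:=v_j$ on $A\cap B_j$, and $v:=0$ outside $A$. Regard $u$ and $\varrho$ as functions on $Y$ that vanish outside $\mathcal Y$. The inequality
\begin{align*}
E(x,y)-R(x,y)\leq v(x)+u(y)+\varrho(y)
\end{align*}
holds for $x\in A$, $y\in\mathcal Y$ by \eqref{eq: certificate}. It holds for $x\notin A$, $y\notin\mathcal Y$ because $E=0$ there. In the two remaining cases it holds after adding $CN\eps$ to the right side. Hence
\begin{align*}
J(S_1)\leq\int v\,d\mu+\int(u+\varrho)\,d\nu_0+CN\eps\,\mu(A\triangle A_1).
\end{align*}
On the other hand, \eqref{eq: E} with $k=j^*$ gives $J(T_0)\geq\int v\,d\mu+\int(u-\varrho)\,d\nu_0$. Finally, by \eqref{eq: small masses},
\begin{align*}
\int\varrho\,d\nu_0\lesssim N\eps\sigma^{n+2}=N\eps\delta\cdot\sigma N^\theta=o(N\eps\delta),
\end{align*}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: unstable}]
Lemmas \ref{lem: gain} and \ref{lem: certificate} give $\mu(A\triangle A_1)\gtrsim\delta$. At almost every point of this set, one of the maps $T_{\nu_0}$, $T_{\nu_1}$ is within $o(1)$ of $\bar y$, while the other is at distance $\gtrsim1$ from $\bar y$. Therefore
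\begin{align*}
\int_Xd(T_{\nu_0},T_{\nu_1})^2\,d\mu\gtrsim\delta=N^{-(n+1)(1+2\theta)-\theta}.
\end{align*}
By \eqref{eq: W small} we have $W_2(\nu_0,\nu_1)^2\lesssim N^{-3(n+1)(1+2\theta)-1}$. If $\mu$ is $\alpha$-stable, letting $N\to\infty$ gives
\begin{align*}
\alpha\leq\frac{(n+1)(1+2\theta)+\theta}{3(n+1)(1+2\theta)+1}.
\end{align*}
Now let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: equivalence}]
Let $X=\overline B_r(\bar x)$ and $Y=\overline B_r(\bar y)$, with $r$ small. The inverse function theorem gives \eqref{Twist}. Condition \eqref{Conv} holds because diffeomorphisms that are uniformly bounded in $C^2$, together with their inverses, map sufficiently small balls to convex sets. The uniform measure on $X$ is almost log-concave by the observation after Definition \ref{def: LC}. So (1) implies (2) by Theorem \ref{thm: stable}. Clearly (2) implies (3), and (3) implies (1) by Theorem \ref{thm: unstable}.
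\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: symmetric}]
Stability under nonnegative curvature was proved in Section \ref{sec: maps}. If some sectional curvature at $\bar x$ is negative, then \eqref{MTW} fails at $(\bar x,\bar x)$ by Loeper's formula, recalled after Corollary \ref{cor: equivalence}. Theorem \ref{thm: unstable} then applies with $X=Y=M$.
\end{proof}

\end{document}
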